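# Pathwise uniqueness for the stochastic heat equation with distributional drift of regularity above −3/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove strong existence, pathwise uniqueness and Lipschitz stability for the stochastic heat equation with additive space-time white noise and drift in $\mathcal C^\alpha=B^\alpha_{\infty,\infty}$, for every $\alpha>-3/2$. The previous threshold was $\alpha=-1$. The result covers the whole range in which weak solutions were known to exist. It holds for systems, for drifts depending on time and space, and on the real line. In this generality, stability with respect to the drift fails below $-3/2$.

## 1. Introduction

Consider
$$\partial_tu=\tfrac12\partial_x^2u+b(t,x,u)+\dot W,\qquad t\in[0,1],\quad x\in D,\quad u_t(x)\in\mathbb R^d. \tag{1}$$
Here $W$ is an $\mathbb R^d$-valued space-time white noise and $b$ is a distribution in its last variable. The domain $D$ is $\mathbb R$, the circle $\mathbb R/\mathbb Z$, or $[0,1]$ with Neumann boundary conditions.

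### 1.1. Previous results

The following results concern $d=1$ and $b=b(u)$.

- Gyöngy and Pardoux [8] proved strong well-posedness for bounded and for suitably integrable drifts.
- Athreya, Butkovsky, Lê and Mytnik [1] treated $b\in B^\beta_{q,\infty}$. They proved strong well-posedness when $\beta-1/q\ge-1$ and $\beta>-1$, and weak existence when $\beta-1/q>-3/2$. For $b\in\mathcal C^\alpha$ these conditions are $\alpha>-1$ and $\alpha>-3/2$.
- Dareiotis, Holland and Lê [4] reached $\alpha>-1$ for multiplicative noise.
- Butkovsky and Mytnik [2] proved uniqueness in law for $\alpha>-3/2$ on the two bounded domains.

To my knowledge, strong existence and pathwise uniqueness have remained open for $-3/2<\alpha<-1$. On $\mathbb R$, so has uniqueness in law.

The threshold $-1$ has a natural explanation [1, 2]. At a fixed spatial point, the linear solution behaves like fractional Brownian motion with $H=1/4$, for which the Catellier–Gubinelli condition [3] is $\alpha>1-1/(2H)=-1$. For SDEs this barrier is real. Hess-Childs and Rowan [9] construct planar time-dependent drifts below it for which arbitrarily close trajectories separate instantly. We show that the heat equation has no such barrier at $-1$.

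### 1.2. Results

Let $P_t$ be the heat semigroup on $D$, with kernel $p_t$, and put
$$V_{s,t}(x)=\int_s^t\!\!\int_Dp_{t-r}(x,y)\,W(dr,dy).$$
Let $G_\sigma$ be convolution on $\mathbb R^d$ with the Gaussian of covariance $\sigma I$. For $\alpha<0$ define
$$\|b\|_{\mathcal C^\alpha}=\sup_{t,x}\ \sup_{0<\sigma\le1}\sigma^{-\alpha/2}\|G_\sigma b(t,x,\cdot)\|_\infty ,$$
where each $G_\sigma b$ is assumed jointly measurable. For $b=b(u)$ this is a standard equivalent norm on $B^\alpha_{\infty,\infty}$. The norms increase with $\alpha$, so it suffices to consider $\alpha<-1$.

Call $g(t,x,v)$ *regular* if it is bounded, measurable and smooth in $v$, with each $v$-derivative bounded. Write $g_r(\varphi)(y)=g(r,y,\varphi(y))$ and
$$A^g_{s,t}[u]=\int_s^tP_{t-r}\,g_r(u_r)\,dr .$$
For a field $R_t(x)$, write $R_{s,t}=R_t-P_{t-s}R_s$.

**Definition.** Let $W$ be a white noise for a filtration $(\mathcal F_t)$, and let $u_0$ be bounded and measurable. A *solution* of (1) is a field $u_t=P_tu_0+V_{0,t}+K_t$, where $K$ is continuous and adapted, $K_0=0$, and:

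- **(S1)** For some finite $N$, $\sup_x\|K_{s,t}(x)\|_{L^2(\Omega)}\le N(t-s)^{5/8}$ for all $s\le t$.
- **(S2)** For some $\alpha'>-3/2$ there are regular $g^n$ with $\|g^n-b\|_{\mathcal C^{\alpha'}}\to0$ such that $A^{g^n}_{0,t}[u](x)\to K_t(x)$ in probability for each $(t,x)$.

This includes all solutions in the class $\mathcal V(5/8)$ of [1], which is the uniqueness class of [2].

**Theorem 1.** *Let $d\ge1$, $\alpha\in(-3/2,-1)$ and $\|b\|_{\mathcal C^\alpha}\le B$.*

**(a) Strong existence.** *There is a solution adapted to the completed filtration of $W$. For every $m\ge2$ it satisfies $\sup_x\|K_{s,t}(x)\|_{L^m}\le C(t-s)^{1+\alpha/4}$. For every $\alpha'>-3/2$ and every sequence of regular $g^n\to b$ in $\mathcal C^{\alpha'}$, the convergence in (S2) holds locally uniformly, in probability.*

**(b) Pathwise uniqueness.** *Any two solutions with the same $u_0$ and $W$ coincide, even if they are adapted to different filtrations.*

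**(c) Stability.** *If $\tilde u$ is the solution with data $\tilde u_0,\tilde b$ and the same noise, and $\|\tilde b\|_{\mathcal C^\alpha}\le B$, then*
$$\sup_{t,x}\|u_t(x)-\tilde u_t(x)\|_{L^m}\le C\big(\|u_0-\tilde u_0\|_\infty+\|b-\tilde b\|_{\mathcal C^\alpha}\big).$$
*The constants depend only on $\alpha,B,m,d,D$.*

Since $B^\beta_{q,\infty}(\mathbb R)\subset\mathcal C^{\beta-1/q}$, every weak solution constructed in [1] is therefore strong and pathwise unique. New examples include the finite parts of $|u|^{-\gamma}$ for $1<\gamma<3/2$.

**Theorem 2.** *Let $D=\mathbb R$, $u_0=0$ and $d\ge1$. There are $c\in\mathbb R^d\setminus\{0\}$ and regular drifts $b^n$, bounded in $\mathcal C^{-3/2}$ and tending to $0$ in $\mathcal C^\alpha$ for every $\alpha<-3/2$, whose solutions satisfy*
$$u^n_t(x)\to V_{0,t}(x)+ct\quad\text{in }L^2(\Omega)\text{ for all }t,x.$$
*For $d\ge2$ the drifts depend only on $u$. For $d=1$ they depend on $(t,u)$.*

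Thus no solution theory for this class of equations is continuous in the $\mathcal C^\alpha$ norm of the drift when $\alpha<-3/2$. Theorem 2 does not assert nonuniqueness for an individual drift. It also leaves open whether autonomous scalar drifts allow a lower threshold.

### 1.3. Method

The main idea comes from the numerical analysis of Jentzen, Kloeden and Winkel [10, §6.1.1]. They use the exact increments $V_{s,t}$ to make errors from different time steps orthogonal. They also move the derivative of the nonlinearity, by taking adjoints, onto a test function smoothed by the semigroup. An error is then measured in a weaker norm, at the cost of a singular factor that can be summed. See [6] for later numerical work in this direction.

We apply the second device to the orthogonal terms produced by the first. Put
$$a=\frac{3+\alpha}4\in\Big(\frac38,\frac12\Big).$$
A step of length $h$ contributes a martingale difference with Lipschitz constant $h^a$. Summing such terms requires $a>1/2$, which is the old condition $\alpha>-1$. After testing against the heat kernel at time distance $\tau$, the constant improves to $h^{a+1/4}\tau^{-1/4}$. This is Step 4 of Section 4.

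The conditional means have no such orthogonality. We control them by a localized Girsanov coupling, a finite-difference form of the Bismut–Elworthy–Li formula [7]. Girsanov couplings were used for uniqueness in law in [2]. Our dyadic sums follow Lê's stochastic sewing [11]. Comparing an arbitrary solution with a regular flow follows Davie [5] and Shaposhnikov [12].

## 2. Preliminaries

Fix $\alpha\in(-3/2,-1)$, $B$ and $m\ge2$. Constants $C$ depend only on $\alpha,B,m,d,D$. They never depend on bounds for the derivatives of a regular drift.

We write $\|\cdot\|$ for the $L^m(\Omega)$ norm. For a random field $w$, $\|w\|$ is the function $y\mapsto\|w(y)\|$. Inequalities between functions on $D$ are pointwise. For martingale differences we use the Burkholder–Minkowski inequality
$$\Big\|\sum_i\xi_i\Big\|^2\le C\sum_i\|\xi_i\|^2. \tag{2}$$

### 2.1. Kernels and local norms

Let $|x-y|$ denote the distance on $D$. The kernels $p_t$ are symmetric and Markov. For $t\le2$ they satisfy
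$$p_t(x,x)\ge(2\pi t)^{-1/2},\qquad p_t(x,y)\le Ct^{-1/2}e^{-|x-y|^2/(4t)},$$
$$\int_D|p_t(x,y)-p_t(x',y)|\,dy\le Ct^{-1/2}|x-x'|. \tag{3}$$
Let $Q_t$ be the operator with kernel $t^{-1/2}e^{-|x-y|/\sqrt t}$, and let $Q_0$ be the identity. Then $Q_t1\le2$, and $P_t\le CQ_t$ on nonnegative functions.

**Lemma 3.** *For $f\ge0$ we have $Q_sQ_tf\le CQ_{s+t}f$. If moreover $f$ vanishes within distance $\ell\sqrt h$ of $x$, then*
$$Q_hQ_hf(x)\le Ce^{-\ell/12}Q_{2h}f(x).$$

*Proof.* By symmetry of the kernels assume $0<s\le t$. Then
$$\frac{|x-y|}{\sqrt s}+\frac{|y-z|}{\sqrt t}\ge\frac{|x-z|}{\sqrt{s+t}}+(1-2^{-1/2})\frac{|x-y|}{\sqrt s}.$$
Integration in $y$ gives the first claim. For the second, use $|x-y|+|y-z|\ge\frac45|x-z|+\frac15|x-y|$ and $\frac45-2^{-1/2}>\frac1{12}$. ∎

For a deterministic or random field $w$, define
$$[w]_t=\big(Q_t\|w\|^2\big)^{1/2}.$$
Lemma 3 and Jensen's inequality give the composition rule
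$$\|v\|\le c\,[w]_s\quad\Longrightarrow\quad P_t\|v\|+[v]_t\le Cc\,[w]_{s+t}. \tag{4}$$

Our state space is $\mathcal H=L^2(D,e^{-|x|}dx;\mathbb R^d)$. We repeatedly use the following *freezing principle*. Let $F$ be a jointly measurable random map on $\mathcal H$, independent of $\mathcal F_s$. Suppose that
$$\|F(\varphi)-F(\psi)\|\le c\,[\varphi-\psi]_t$$
for deterministic $\varphi,\psi$. Then the same bound holds for $\mathcal F_s$-measurable $\varphi,\psi$. To see this, condition on $\mathcal F_s$ and apply Minkowski's inequality in $L^{m/2}$. Bounds on $\|F(\varphi)\|$ that are uniform in $\varphi$ extend in the same way.

### 2.2. Regular flows

Set $Z_{s,t}(\varphi)=P_{t-s}\varphi+V_{s,t}$. For regular $b$ and $\varphi\in\mathcal H$, pathwise Picard iteration gives a unique solution of
$$S_{s,t}(\varphi)=Z_{s,t}(\varphi)+K_{s,t}(\varphi),\qquad K_{s,t}(\varphi)=\int_s^tP_{t-r}\,b_r(S_{s,r}(\varphi))\,dr.$$
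These maps are jointly measurable, independent of $\mathcal F_s$, and satisfy $S_{s,t}=S_{r,t}\circ S_{s,r}$. Iterating the equation gives
$$|K_{s,t}(\varphi)-K_{s,t}(\psi)|\le\big(e^{\|\nabla b\|_\infty(t-s)}-1\big)P_{t-s}|\varphi-\psi|. \tag{5}$$
We use (5) only for qualitative finiteness.

### 2.3. The averaged drift

Each component of $V_{q,r}(y)$ has variance
$$\sigma(r-q,y)=\int_0^{r-q}p_{2\tau}(y,y)\,d\tau\asymp(r-q)^{1/2}.$$
For regular $g$, set $g^{q,r}(y,\cdot)=G_{\sigma(r-q,y)}g(r,y,\cdot)$. Gaussian smoothing gives
$$|\nabla^kg^{q,r}|\le C\|g\|_{\mathcal C^\alpha}(r-q)^{a-(3+k)/4},\qquad k=0,1,2. \tag{6}$$
Suppressing the argument $y$, define the deterministic map
$$\Phi^g_{s,t}(\varphi)=\int_s^tP_{t-r}\,g^{s,r}(P_{r-s}\varphi)\,dr=\mathbb E\int_s^tP_{t-r}\,g_r(Z_{s,r}(\varphi))\,dr.$$
The Markov property of $Z$ gives
$$\Phi^g_{s,s+2h}(\varphi)=P_h\Phi^g_{s,s+h}(\varphi)+\mathbb E\,\Phi^g_{s+h,s+2h}(Z_{s,s+h}(\varphi)). \tag{7}$$

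Write $\Phi=\Phi^g_{s,s+h}$. By (6),
$$|\Phi(\varphi)|\le C\|g\|_{\mathcal C^\alpha}h^{a+1/4},\qquad|\Phi(\varphi)-\Phi(\psi)|\le C\|g\|_{\mathcal C^\alpha}h^aP_h|\varphi-\psi|, \tag{8}$$
and
$$\begin{aligned}&|\Phi(\varphi+\chi)-\Phi(\varphi)-\Phi(\psi+\chi')+\Phi(\psi)|\\&\quad\le C\|g\|_{\mathcal C^\alpha}\Big(h^aP_h|\chi-\chi'|+\int_0^hr^{a-5/4}P_{h-r}\big(P_r|\chi|\cdot P_r|\varphi-\psi|\big)\,dr\Big).\end{aligned} \tag{9}$$
The singularity is integrable because $a>1/4$.

Finally, let $u_q=Z_{s,q}(u_s)+\int_s^qP_{q-\tau}f_\tau\,d\tau$, with $f$ bounded and progressively measurable. For fixed $(r,y)$, the process $X_q=P_{r-q}u_q(y)$, $q\in[s,r]$, is a semimartingale with quadratic variation $p_{2(r-q)}(y,y)I\,dq$. In Itô's formula the second-order term cancels $\partial_qg^{q,r}$, leaving
$$d\,g^{q,r}(y,X_q)=\nabla g^{q,r}(y,X_q)\Big(P_{r-q}f_q(y)\,dq+\int_Dp_{r-q}(y,z)\,W(dq,dz)\Big). \tag{10}$$

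## 3. Size estimates

The next lemma is a version of the regularization estimates of [1]. We include the proof.

**Lemma 4.** *Let $\kappa\in[5/8,1]$. Let $u$ be a progressively measurable $\mathcal H$-valued process with*
$$\|u_r-Z_{q,r}(u_q)\|\le N(r-q)^\kappa\qquad(s\le q\le r\le t).$$
*Then, for regular $g$,*
$$\|A^g_{s,t}[u]\|\le C\|g\|_{\mathcal C^\alpha}\big((t-s)^{a+1/4}+N(t-s)^{a+\kappa}\big),$$
$$\big\|\mathbb E(A^g_{s,t}[u]\mid\mathcal F_s)-\Phi^g_{s,t}(u_s)\big\|\le C\|g\|_{\mathcal C^\alpha}N(t-s)^{a+\kappa}.$$

*Proof.* With $h=2^{-n}(t-s)$ and $t_i=s+ih$, put
$$\Sigma_n=\sum_{i<2^n}P_{t-t_{i+1}}\Phi^g_{t_i,t_{i+1}}(u_{t_i}).$$
Then $\Sigma_0=\Phi^g_{s,t}(u_s)$, and $\|A^g_{s,t}[u]-\Sigma_n\|\le C\|\nabla g\|_\infty(h^{1/4}+Nh^\kappa)\to0$.

By (7), $\Sigma_n-\Sigma_{n-1}$ is the sum over $q\in\{s,s+2h,\dots,t-2h\}$ of $P_{t-q-2h}$ applied to
$$\big(\Phi(u_{q+h})-\Phi(Z)\big)+\big(\Phi(Z)-\mathbb E(\Phi(Z)\mid\mathcal F_q)\big),$$
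where $\Phi=\Phi^g_{q+h,q+2h}$ and $Z=Z_{q,q+h}(u_q)$.

By (8), the first brackets contribute at most $C\|g\|_{\mathcal C^\alpha}2^nNh^{a+\kappa}$. The second brackets are martingale differences. They contribute at most $C\|g\|_{\mathcal C^\alpha}2^{n/2}h^{a+1/4}$, and they vanish under $\mathbb E(\cdot\mid\mathcal F_s)$. Both bounds are summable in $n$, since $a+\kappa>1$ and $a+1/4>1/2$. ∎

For the rest of Sections 3 and 4, let $b$ be regular with $\|b\|_{\mathcal C^\alpha}\le B$. Write $\Phi=\Phi^b$ and define the deterministic maps
$$U_{s,t}(\varphi)=\mathbb EK_{s,t}(\varphi),\qquad\rho_{s,t}=U_{s,t}-\Phi_{s,t}.$$

**Corollary 5.** *Uniformly in $\varphi$,*
$$\|K_{s,t}(\varphi)\|\le C(t-s)^{a+1/4},\qquad|\rho_{s,t}(\varphi)|\le C(t-s)^{2a+1/4}. \tag{11}$$

*Proof.* Let $N(T)$ be the best constant in the first bound for $t-s\le T$. It is finite because $b$ is bounded. By freezing, Lemma 4 applies to $u_r=S_{s,r}(\varphi)$ with $\kappa=a+1/4$ and $N=N(T)$. Taking $g=b$ gives
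$$N(T)\le C(1+N(T)T^a).$$
Hence $N(T)\le C$ for a fixed small $T$. Longer intervals are split into a bounded number of such pieces. The second estimate of Lemma 4 then bounds $\rho$. ∎

## 4. A uniform Lipschitz estimate

**Proposition 6.** *For $0\le s<t\le1$ and $\varphi,\psi\in\mathcal H$,*
$$\|K_{s,t}(\varphi)-K_{s,t}(\psi)\|\le C(t-s)^a[\varphi-\psi]_{t-s}.$$

*Proof.* Write $w=\varphi-\psi$. Let $L=L(T)$ and $\Lambda=\Lambda(T)$ be the smallest constants such that, for all deterministic $\varphi,\psi$ and all $t-s\le T$,
$$\|K_{s,t}(\varphi)-K_{s,t}(\psi)\|\le L(t-s)^a[w]_{t-s},$$
$$|\rho_{s,t}(\varphi)-\rho_{s,t}(\psi)|\le\Lambda(t-s)^{2a}[w]_{t-s}.$$
Both are finite. This follows from (5), from $|\Phi_{s,t}(\varphi)-\Phi_{s,t}(\psi)|\le\|\nabla b\|_\infty(t-s)P_{t-s}|w|$, and from $2a<1$.

In Steps 1–5 we assume
$$L(T/2)\,T^a\le1. \tag{H}$$
By (H), the flow property, freezing and (4),
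$$\|S_{s,t}(\varphi)-S_{s,t}(\psi)\|\le C[w]_{t-s}\qquad(t-s\le T). \tag{12}$$
All time intervals in these steps have length at most $T$.

Decompose $U_{s+h,s+2h}(S_{s,s+h}(\varphi))$ as the sum of the three terms
$$\begin{aligned}\Psi_{s,h}(\varphi)&=\Phi_{s+h,s+2h}(Z_{s,s+h}(\varphi)),\\\Delta_{s,h}(\varphi)&=\Phi_{s+h,s+2h}(S_{s,s+h}(\varphi))-\Psi_{s,h}(\varphi),\\Y_{s,h}(\varphi)&=\rho_{s+h,s+2h}(S_{s,s+h}(\varphi)).\end{aligned}$$
The flow property gives
$$U_{s,s+2h}=P_hU_{s,s+h}+\mathbb E(\Psi_{s,h}+\Delta_{s,h}+Y_{s,h}). \tag{13}$$

**Step 1: the remainders.** Apply (9) at the points $Z_{s,s+h}(\varphi)$ and $Z_{s,s+h}(\psi)$, with increments $\chi=K_{s,s+h}(\varphi)$ and $\chi'=K_{s,s+h}(\psi)$. The two points differ by the deterministic function $P_hw$. By (11) and (4),
$$\|\Delta_{s,h}(\varphi)-\Delta_{s,h}(\psi)\|\le C(1+L)h^{2a}[w]_{2h}. \tag{14}$$
The definition of $\Lambda$, together with (12), gives
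$$\|Y_{s,h}(\varphi)-Y_{s,h}(\psi)\|\le C\Lambda h^{2a}\big(Q_hQ_h|w|^2\big)^{1/2}\le C\Lambda h^{2a}[w]_{2h}. \tag{15}$$

**Step 2: a coupling.** We claim that for bounded measurable $F$ on $\mathcal H$ and $w\in L^2(D)$,
$$|\mathbb EF(S_{s,s+h}(\varphi))-\mathbb EF(S_{s,s+h}(\psi))|\le C\|F\|_\infty h^{-1/2}\|w\|_{L^2(D)}. \tag{16}$$

Let $u^\theta_r=S_{s,r}(\psi+\theta w)$. Since $b$ is regular and $P_{r-s}|w|\le C(r-s)^{-1/4}\|w\|_{L^2(D)}$, the fixed point defining $u^\theta$ is continuously differentiable in $\theta$. Its derivative satisfies
$$J^\theta_r=P_{r-s}w+\int_s^rP_{r-q}\,\partial_\theta\big(b_q(u^\theta_q)\big)\,dq.$$
By (5), $\|J^\theta_r\|_{L^2(D)}$ has a deterministic bound. By (12) and Fatou's lemma, $\|J^\theta_r\|\le C[w]_{r-s}$. Integrating in space gives
$$\mathbb E\|J^\theta_r\|_{L^2(D)}^2\le C\|w\|_{L^2(D)}^2.$$

Put $\theta(r)=1-(r-s)/h$, $v_r=u_r^{\theta(r)}$ and $f_r=-h^{-1}J_r^{\theta(r)}$. The equation for $J$ and Fubini's theorem give
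$$\int_s^rP_{r-q}f_q\,dq=(\theta(r)-1)P_{r-s}w+\int_s^rP_{r-q}\big(b_q(u_q^{\theta(r)})-b_q(v_q)\big)\,dq.$$
Consequently
$$v_r=Z_{s,r}(\varphi)+\int_s^rP_{r-q}\big(b_q(v_q)+f_q\big)\,dq,\qquad v_{s+h}=S_{s,s+h}(\psi).$$

By Girsanov's theorem, $W+\int f\,dq$ is a white noise under an equivalent measure $\tilde{\mathbb P}$. Under $\tilde{\mathbb P}$, the field $v_{s+h}$ has the law that $S_{s,s+h}(\varphi)$ has under $\mathbb P$. Moreover,
$$\mathrm{KL}(\mathbb P\mid\tilde{\mathbb P})=\tfrac12\mathbb E\int_s^{s+h}\|f_r\|_{L^2(D)}^2\,dr\le Ch^{-1}\|w\|_{L^2(D)}^2.$$
Pinsker's inequality proves (16).

**Step 3: the mean.** We show that
$$\Lambda\le C(1+L). \tag{17}$$
Fix $x$ and $\ell\ge1$. Split $w=w_1+w_2$, where $w_1$ is the restriction of $w$ to $\{y:|y-x|\le\ell\sqrt h\}$. Then
$$\|w_1\|_{L^2(D)}\le Ce^{\ell/2}h^{1/4}[w]_{2h}(x).$$
Compare $\psi$ with $\psi+w_1$ by (16), using $F=\rho_{s+h,s+2h}(\cdot)(x)$, which is bounded by $Ch^{2a+1/4}$. Compare $\psi+w_1$ with $\varphi$ by the first inequality in (15) and the second part of Lemma 3. We obtain
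$$|\mathbb EY_{s,h}(\varphi)-\mathbb EY_{s,h}(\psi)|\le C\big(e^{\ell/2}+e^{-\ell/24}\Lambda\big)h^{2a}[w]_{2h} \tag{18}$$
at every $x$, with $C$ independent of $\ell$.

Subtracting (7) from (13) gives
$$\rho_{s,s+2h}=P_h\rho_{s,s+h}+\mathbb E\Delta_{s,h}+\mathbb EY_{s,h}.$$
Iterate this identity with $h_j=2^{-j}(t-s)$. The last term vanishes in the limit by (11), so
$$\rho_{s,t}=\sum_{j\ge1}P_{t-s-2h_j}\big(\mathbb E\Delta_{s,h_j}+\mathbb EY_{s,h_j}\big).$$
Now (14), (18) and (4) imply
$$\Lambda\le C(1+L+e^{\ell/2})+Ce^{-\ell/24}\Lambda.$$
Fix $\ell$ so that $Ce^{-\ell/24}\le1/2$. Since $\Lambda<\infty$, (17) follows.

**Step 4: the gain from spatial averaging.** Let $\bar\Psi=\Psi-\mathbb E\Psi$. We claim that for $t\ge s+2h$,
$$\big\|P_{t-s-2h}\big(\bar\Psi_{s,h}(\varphi)-\bar\Psi_{s,h}(\psi)\big)\big\|\le Ch^{a+1/4}(t-s)^{-1/4}[w]_{t-s}. \tag{19}$$

Apply (10) with $f=0$ on $[s,s+h]$, for each $r\in[s+h,s+2h]$. By stochastic Fubini, the random variable in (19), evaluated at $x$, equals
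$$\int_s^{s+h}\!\!\int_DH(q,z)\,W(dq,dz),$$
where
$$H(q,z)=\int_{s+h}^{s+2h}\!\!\int_Dp_{t-r}(x,y)\,M_{q,r}(y)\,p_{r-q}(y,z)\,dy\,dr,$$
$$M_{q,r}=\nabla b^{q,r}(P_{r-q}Z_{s,q}(\varphi))-\nabla b^{q,r}(P_{r-q}Z_{s,q}(\psi)).$$
This is the adjoint step: the derivative of the nonlinearity now acts on the test function $p_{t-r}(x,\cdot)$.

Since $q\le s+h$, (6) gives
$$|M_{q,r}|\le C(r-s-h)^{a-5/4}P_{r-s}|w|.$$
Set
$$I_{q,r}(z)=\int_Dp_{t-r}(x,y)\,P_{r-s}|w|(y)\,p_{r-q}(y,z)\,dy.$$
By the Cauchy–Schwarz and Jensen inequalities,
$$I_{q,r}(z)^2\le p_{t-q}(x,z)\int_Dp_{t-r}(x,y)\,P_{r-s}(|w|^2)(y)\,p_{r-q}(y,z)\,dy.$$
As $t-q\ge(t-s)/2$, it follows that
$$\|I_{q,r}\|_{L^2(D)}^2\le C(t-s)^{-1/2}P_{t-s}(|w|^2)(x).$$
Minkowski's inequality in $r$ yields the deterministic bound
$$\|H(q,\cdot)\|_{L^2(D)}\le Ch^{a-1/4}(t-s)^{-1/4}[w]_{t-s}(x).$$
The Burkholder–Davis–Gundy inequality contributes a factor $h^{1/2}$ and proves (19).

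**Step 5: summation.** Let $\xi_{q,h}$ be the random map $\Psi_{q,h}+\Delta_{q,h}+Y_{q,h}$ minus its expectation. By (14), (15), (17), (19) and (4),
$$\big\|P_{t-q-2h}\big(\xi_{q,h}(\varphi)-\xi_{q,h}(\psi)\big)\big\|\le C\big(h^{a+1/4}(t-q)^{-1/4}+(1+L)h^{2a}\big)[w]_{t-q}. \tag{20}$$

With $h=2^{-n}(t-s)$ and $t_i=s+ih$, define
$$\Sigma_n(\varphi)=\sum_{i<2^n}P_{t-t_{i+1}}U_{t_i,t_{i+1}}(S_{s,t_i}(\varphi)).$$
The difference $K_{s,t}(\varphi)-\Sigma_n(\varphi)$ is a sum of $2^n$ martingale differences, each bounded by $2\|b\|_\infty h$. It therefore tends to $0$ in $L^m$. By (13),
$$(\Sigma_n-\Sigma_{n-1})(\varphi)=\sum_{q\in\{s,s+2h,\dots,t-2h\}}P_{t-q-2h}\,\xi_{q,h}(S_{s,q}(\varphi)).$$
The term indexed by $q$ is $\mathcal F_{q+h}$-measurable and centred given $\mathcal F_q$. Apply (2), then (20) with freezing, then (12) and (4):
$$\begin{aligned}&\big\|(\Sigma_n-\Sigma_{n-1})(\varphi)-(\Sigma_n-\Sigma_{n-1})(\psi)\big\|^2\\&\quad\le C\sum_q\big(h^{2a+1/2}(t-q)^{-1/2}+(1+L)^2h^{4a}\big)[w]_{t-s}^2\\&\quad\le C\big(2^{-n(2a-1/2)}(t-s)^{2a}+(1+L)^22^{-n(4a-1)}(t-s)^{4a}\big)[w]_{t-s}^2.\end{aligned}$$
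Here we used $\sum_q(t-q)^{-1/2}\le C(t-s)^{1/2}/h$. The square roots are summable in $n$ because $a>1/4$.

The term $\Sigma_0=\Phi_{s,t}+\rho_{s,t}$ is controlled by (8) and (17). Altogether,
$$L\le C+C(1+L)T^a. \tag{21}$$

**Step 6: removing (H).** By (21), there are $T_*\in(0,1]$ and $L_*<\infty$, depending only on $\alpha,B,m,d,D$, such that (H) and $T\le T_*$ imply $L(T)\le L_*$. Decrease $T_*$ so that $L_*T_*^a\le1$.

Since $L(1)<\infty$, (H) holds at $T=2^{-j}T_*$ for large $j$. If it holds at some $T\le T_*/2$, then $L(T)(2T)^a\le1$, so it holds at $2T$. By induction, $L(T_*)\le L_*$.

Composing a bounded number of flows now extends (12) to all $0\le s<t\le1$. For $t-s>T_*$, subtracting $P_{t-s}w$ in (12) gives the proposition. ∎

## 5. Proof of Theorem 1

We write $S^g$ for the flow with regular drift $g$.

**Lemma 7.** *Let $g$ be regular with $\|g\|_{\mathcal C^\alpha}\le B$. Suppose that $y$ is adapted and*
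$$y_t=Z_{0,t}(u_0)+A^g_{0,t}[y]+R_t,\qquad R_0=0,\qquad\|R_{s,t}\|\le\varepsilon(t-s)^{5/8}.$$
*Then $\|y_t-S^g_{0,t}(u_0)\|\le C\varepsilon$.*

*Proof.* Let $S$ and $K$ refer to the drift $g$. Put
$$\mathcal E_{s,t}=y_t-S_{s,t}(y_s)-R_{s,t}=\int_s^tP_{t-r}\big(g_r(y_r)-g_r(S_{s,r}(y_s))\big)\,dr,$$
and let $e(h)=\sup_{s,x}\|\mathcal E_{s,s+h}(x)\|$. First, $e(h)\le2\|g\|_\infty h$. Inserting this bound in the integral gives
$$e(h)\le\|\nabla g\|_\infty h\big(2\|g\|_\infty h+\varepsilon h^{5/8}\big)=o(h).$$

For $r=s+h$ and $t=s+2h$, the flow property gives
$$\mathcal E_{s,t}=\mathcal E_{r,t}+P_h\mathcal E_{s,r}+K_{r,t}(y_r)-K_{r,t}(S_{s,r}(y_s)).$$
By Proposition 6 and freezing,
$$\frac{e(2h)}{2h}\le(1+Ch^a)\frac{e(h)}h+C\varepsilon h^{a-3/8}.$$
Iterate along $h=2^{-j}t$. The product of the factors $1+Ch^a$ is bounded, $a>3/8$, and $e(h)/h\to0$. Hence $e(t)\le C\varepsilon t$, which proves the lemma. ∎

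**Lemma 8.** *If $R_0=0$ and $\|R_{s,t}\|\le\varepsilon(t-s)^{5/8}$, then*
$$\|R_t(x)-R_s(x')\|\le C\varepsilon\big(|x-x'|+|t-s|^{1/2}\big).$$

*Proof.* With $h_j=2^{-j}t$ we have $R_t=\sum_{j\ge1}P_{h_j}R_{t-2h_j,t-h_j}$ in $L^m$. By (3),
$$\|R_t(x)-R_t(x')\|\le C\varepsilon|x-x'|\sum_jh_j^{1/8}.$$
For time increments use this bound and
$$R_t(x)-R_s(x)=R_{s,t}(x)+\int_Dp_{t-s}(x,y)\big(R_s(y)-R_s(x)\big)\,dy.\qquad∎$$

**Stability for regular drifts.** Let $g,\tilde g$ be regular with norms at most $B$. The process $y=S^{\tilde g}_{0,\cdot}(u_0)$ satisfies the equation in Lemma 7 with $R=A^{\tilde g-g}_{0,\cdot}[y]$. By Lemma 4 and (11), we may take $\varepsilon=C\|g-\tilde g\|_{\mathcal C^\alpha}$. Using Proposition 6 to change the initial condition, we get
$$\|S^g_{0,t}(u_0)-S^{\tilde g}_{0,t}(\tilde u_0)\|\le C\big(\|u_0-\tilde u_0\|_\infty+\|g-\tilde g\|_{\mathcal C^\alpha}\big). \tag{22}$$
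All preceding results also hold with any $\alpha'\in(-3/2,\alpha)$ in place of $\alpha$. In (a) and (S2) we may assume that $\alpha'$ lies in this interval.

**Existence.** Let $b^n=G_{1/n}b$. These drifts are regular, and
$$\|b^n\|_{\mathcal C^\alpha}\le B,\qquad\|b^n-b\|_{\mathcal C^{\alpha'}}\le Cn^{-(\alpha-\alpha')/2}.$$
The second bound follows from $\|G_\sigma(b^n-b)\|_\infty\le C\sigma^{\alpha/2}\min\{1,(n\sigma)^{-1}\}$.

Write $u^n_t=S^{b^n}_{0,t}(u_0)=Z_{0,t}(u_0)+K^n_t$. By (22) with $\alpha'$, the variables $K^n_t(x)$ converge in every $L^m$, uniformly in $(t,x)$. By (11), Lemma 8 and Kolmogorov's criterion, the limit has a continuous version $K$. It is adapted to the completed filtration of $W$, and
$$\|K_{s,t}\|\le C(t-s)^{a+1/4}=C(t-s)^{1+\alpha/4}.$$
Set $u=Z_{0,\cdot}(u_0)+K$.

For regular $g$, Lemma 4 gives
$$\|A^g_{s,t}[u^n]-K^n_{s,t}\|=\|A^{g-b^n}_{s,t}[u^n]\|\le C\|g-b^n\|_{\mathcal C^{\alpha'}}(t-s)^{5/8}.$$
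Since $g$ is Lipschitz, we can let $n\to\infty$:
$$\|A^g_{s,t}[u]-K_{s,t}\|\le C\|g-b\|_{\mathcal C^{\alpha'}}(t-s)^{5/8}.$$
Lemma 8 and Kolmogorov's criterion, with $m$ large, now give for each compact $D_0\subset D$
$$\mathbb E\sup_{t\le1,\ x\in D_0}|A^g_{0,t}[u](x)-K_t(x)|\le C_{D_0}\|g-b\|_{\mathcal C^{\alpha'}}.$$
This proves (a).

**Uniqueness.** Let $\hat u=Z_{0,\cdot}(u_0)+\hat K$ be any solution, with $N$, $\alpha'$ and $g^n$ as in the definition. Work in its own filtration, with $m=2$. By (S1) and Lemma 4,
$$\|A^{g^k}_{s,t}[\hat u]-A^{g^n}_{s,t}[\hat u]\|\le C(1+N)\|g^k-g^n\|_{\mathcal C^{\alpha'}}(t-s)^{5/8}.$$
Thus the convergence in (S2) holds in $L^2$, uniformly in $(t,x)$. Letting $k\to\infty$ shows that $R=\hat K-A^{g^n}_{0,\cdot}[\hat u]$ satisfies the hypothesis of Lemma 7 with
$$\varepsilon=C(1+N)\|b-g^n\|_{\mathcal C^{\alpha'}}.$$
The $g^n$ are bounded in $\mathcal C^{\alpha'}$, so Lemma 7 gives $S^{g^n}_{0,t}(u_0)(x)\to\hat u_t(x)$ in $L^2$. By (22), the flows with drifts $g^n$ and $b^n$ have the same limit. Hence $\hat K_t(x)=K_t(x)$ almost surely for each $(t,x)$. Continuity gives (b).

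**Stability.** Apply (22) to $G_{1/n}b$ and $G_{1/n}\tilde b$, and let $n\to\infty$. Since $G_{1/n}$ is a contraction in $\mathcal C^\alpha$, this proves (c). ∎

## 6. Proof of Theorem 2

First let $d=2$, and identify $\mathbb R^2$ with $\mathbb C$. For fixed $\lambda\ge0$, put
$$b^n(t,u)=n^{3/2}\exp\big(i(n\operatorname{Re}u+\lambda n^4t)\big).$$
Since $G_\sigma b^n=e^{-n^2\sigma/2}b^n$, we have $\|b^n\|_{\mathcal C^\alpha}\le C_\alpha n^{\alpha+3/2}$ for every $\alpha<0$.

Write $u^n=V_{0,\cdot}+K^n$ and $v=\operatorname{Re}u^n$. In this section $\|\cdot\|$ is the $L^2(\Omega)$ norm. On $\mathbb R$ we have $\sigma(\tau,y)=\sqrt{\tau/\pi}$. Therefore
$$(b^n)^{q,r}=\gamma(n^4(r-q))\,b^n(r,\cdot),\qquad\gamma(\tau)=\exp\big(-\tfrac12\sqrt{\tau/\pi}\big).$$

**Reduction to a bounded integrand.** Apply (10) on $[s,r]$ with $f_q=b^n_q(u^n_q)$, and integrate against $p_{t-r}(x,y)\,dy\,dr$. The initial term is $O(n^{-5/2})$. The integrand of the stochastic integral is bounded by $Cn^{-3/2}p_{t-q}(x,z)$. Hence
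$$\Big\|K^n_{s,t}(x)-\int_s^tF_q(v_q)\,dq\Big\|\le Cn^{-3/2}, \tag{23}$$
where, suppressing the dependence on $n,t,x$,
$$\begin{aligned}F_q(\varphi)=in^4\int_q^t\!\!\iint&\gamma(n^4(r-q))\,p_{t-r}(x,y)\,p_{r-q}(y,z)\\&\times e^{i(nP_{r-q}\varphi(y)+\lambda n^4r)}\cos\big(n\varphi(z)+\lambda n^4q\big)\,dz\,dy\,dr.\end{aligned}$$
For real $\varphi,\psi$ we have
$$|F_q(\varphi)|\le C,\qquad|F_q(\varphi)-F_q(\psi)|\le CnP_{t-q}|\varphi-\psi|(x).$$
In particular, $\|K^n_{s,t}\|\le C(n^{-3/2}+t-s)$ and $\|v_t\|\le C$.

Fix $q\in(0,t)$, let $\delta=n^{-3/2}$, and take $n$ so large that $\delta<q$. Set
$$\mu=P_\delta v_{q-\delta},\qquad\zeta=\mu+\operatorname{Re}V_{q-\delta,q}.$$
Since $v_q-\zeta=\operatorname{Re}K^n_{q-\delta,q}$,
$$\|F_q(v_q)-F_q(\zeta)\|\le Cn^{-1/2}. \tag{24}$$

**The conditional mean.** Substitute $r=q+n^{-4}\tau$ and $z=y+n^{-2}\eta$. With $X=nP_{r-q}\zeta(y)$ and $X'=n\zeta(z)$,
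$$F_q(\zeta)=\frac i2\int_0^{n^4(t-q)}\!\!\iint\gamma(\tau)\,p_{t-r}(x,y)\,p_\tau(0,\eta)\,e^{i\lambda\tau}\Big(e^{i(X-X')}+e^{2i\lambda n^4q}e^{i(X+X')}\Big)\,d\eta\,dy\,d\tau.$$
Given $\mathcal F_{q-\delta}$, the variables $X\pm X'$ are Gaussian. By scaling, their variances are
$$\int_0^{n^4\delta}\|p_{\tau+\theta}(0,\cdot)\pm p_\theta(\eta,\cdot)\|_{L^2(\mathbb R)}^2\,d\theta.$$
For the plus sign this tends to infinity. For the minus sign it tends to a finite limit $\Theta(\tau,\eta)$, since the integrand is $O(\theta^{-1/2})$ at $0$ and $O(\theta^{-3/2})$ at infinity.

The conditional mean of $X-X'$ is $n(P_{r-q}\mu(y)-\mu(z))$. By (3), its $L^2$ norm is at most
$$Cn^{-1}\delta^{-1/2}(\sqrt\tau+|\eta|)=Cn^{-1/4}(\sqrt\tau+|\eta|),$$
uniformly in $y$. Dominated convergence and (24) give
$$\mathbb E\big(F_q(v_q)\mid\mathcal F_{q-\delta}\big)\to c(\lambda):=\frac i2\int_0^\infty e^{i\lambda\tau}\omega(\tau)\,d\tau\quad\text{in }L^2, \tag{25}$$
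where
$$\omega(\tau)=\gamma(\tau)\int_{\mathbb R}p_\tau(0,\eta)\,e^{-\Theta(\tau,\eta)/2}\,d\eta\in(0,\gamma(\tau)].$$

**Conclusion.** The variables $F_q(v_q)-\mathbb E(F_q(v_q)\mid\mathcal F_{q-\delta})$ are bounded, and are orthogonal at times more than $\delta$ apart. Their integral over $[\delta,t]$ is therefore $O(\sqrt\delta)$ in $L^2$. By (23), (25) and dominated convergence,
$$K^n_t(x)\to c(\lambda)t\quad\text{in }L^2.$$

For $\lambda=0$ the drifts depend only on $u$, and $c(0)=\frac i2\int_0^\infty\omega\ne0$. Adding components with zero drift covers every $d\ge2$.

For $d=1$, observe that $v$ solves the closed scalar equation with drift $n^{3/2}\cos(nv+\lambda n^4t)$. Its limiting drift is
$$\operatorname{Re}c(\lambda)=-\tfrac12\int_0^\infty\sin(\lambda\tau)\,\omega(\tau)\,d\tau.$$
This vanishes at $\lambda=0$ and has derivative $-\frac12\int_0^\infty\tau\omega(\tau)\,d\tau<0$ there. It is therefore nonzero for small $\lambda>0$. ∎
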